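\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sph}{\mathbb{S}^{d-1}}
\newcommand{\p}{\partial}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\lesa}{\lesssim}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Large dispersed solutions and finite time blow-up for the cubic Dirac equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cubic Dirac equation in dimension $d=2,3$ is studied at the scale-invariant regularity, uniformly in the mass. Data of arbitrary size are shown to produce global scattering solutions whenever the normalised amplitudes of the dyadic pieces of their free evolution are small in $\ell^2$. The exponent $2$ is optimal. For the Soler and Thirring models and every $p>2$, there are data in a fixed ball of the critical Sobolev space, arbitrarily small in the critical Besov space with summability exponent $p$, whose solutions blow up in finite time.
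\end{abstract}

\maketitle

\section{Introduction}

This paper concerns large solutions of the Cauchy problem
\begin{equation}\label{eq:cd}
-i\gamma^\mu\p_\mu\psi+m\psi=F(\psi),\qquad \psi(0)=f .
\end{equation}
Here $\psi:\R^{1+d}\to\C^{N_d}$ with $d\in\{2,3\}$, $N_2=2$ and $N_3=4$, the mass $m$ is real, and $\gamma^\mu$ are the Dirac matrices. With $\overline\psi=\psi^\dagger\gamma^0$, the main examples are
\[
F(\psi)=(\overline\psi\psi)\psi\quad\text{(Soler)},\qquad
F(\psi)=(\overline\psi\gamma^\mu\psi)\gamma_\mu\psi\quad\text{(Thirring)}.
\]
More generally, $F$ may be any linear combination of terms $(\overline\psi A_1\psi)A_2\psi$ in which the matrices $A_1,A_2$ commute with every $\gamma^0\gamma^j$.

Let $\lr{\xi}_m=(m^2+|\xi|^2)^{1/2}$, $s_d=\frac{d-1}2$ and $\sigma_d=\frac{d-2}2$. Following \cite{CH} we put
\[
\|f\|_{H^{s,\sigma}_m}=\big\||\xi|^\sigma\lr{\xi}_m^{s-\sigma}\widehat f\,\big\|_{L^2},\qquad H=H^{s_d,\sigma_d}_m .
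\]
The critical space $H$ contains $H^{s_d}$, and it equals $\dot H^{s_d}$ if $m=0$. Global existence and scattering for small critical data is due to Bejenaru and Herr \cite{BH1,BH2} for $m\ne0$, and to Bournaveas and Candy \cite{BC} for $m=0$. Candy and Herr \cite[Theorem 1.1]{CH} proved it for small data in $H$, uniformly in $m$.

Large scattering solutions are known close to data satisfying the Majorana condition \cite{Ba,DO2,CHM}. The recent preprint \cite{CHN} of Candy, Herr and Nakanishi constructs further large scattering solutions. Its text was not available to us, so we cannot compare in detail. Its bibliography points to the non-relativistic limit, and we claim no priority over it for the perturbation theory in Theorem \ref{thm:stab} and Remark \ref{rem:limits}.

In \cite[Remarks 1.3 and 5.2]{CH} it is asked whether the small data theorem extends to large dispersed data, as it does for wave maps \cite{ST}. We show that the answer depends on how the dyadic frequencies are summed, and we determine the threshold.

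\subsection{Global existence and scattering for large dispersed data}
Let $\mc U_m(t)$ be the free propagator and let $f_\lambda=P_\lambda f$, $\lambda\in2^\Z$, be the Littlewood--Paley pieces of $f$. We measure dispersion by
\[
D_\lambda(f)=\lambda^{-1}\lr{\lambda}_m^{\frac12}\|\mc U_m(t)f_\lambda\|_{L^\infty(\R_+\times\R^d)}
+\ind_{d=2}\,|m|^{\frac14}\|\mc U_m(t)f_\lambda\|_{L^4(\R_+\times\R^d)} .
\]
The second term is present only if $d=2$ and $m\neq0$, where the low frequencies behave as in a mass-critical Schr\"odinger equation. The solution spaces $S^{s,\sigma}_m$ and $S=S^{s_d,\sigma_d}_m$ are those of \cite{CH}; see Section \ref{sec:setup}.

\begin{theorem}\label{thm:gwp}
Let $d\in\{2,3\}$. For every $M>0$ there are $\eps(M)>0$ and $C(M)$ with the following property. If $m\in\R$ and
\[
\|f\|_H\le M,\qquad \Big(\sum_{\lambda\in2^\Z}D_\lambda(f)^2\Big)^{\frac12}\le\eps(M),
\]
then \eqref{eq:cd} has a unique solution $\psi\in S\cap C(\R_+;H)$. It satisfies $\|\psi\|_S\le C(M)$, and $\mc U_m(-t)\psi(t)$ converges in $H$ as $t\to\infty$. If also $f\in H^{s,\sigma}_m$ with $s\ge s_d$ and $0\le\sigma\le\sigma_d$, then $\psi\in S^{s,\sigma}_m$ and the convergence holds in $H^{s,\sigma}_m$. The solution map from $H$ to $S$ is real analytic near $f$.
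\end{theorem}

The Bernstein and Strichartz inequalities give $D_\lambda(f)\lesa\|f_\lambda\|_H$, so the small data theorem is a special case. For a large example, let $d=3$ or $m=0$, and let the support of $\widehat f$ occupy at most a proportion $\kappa$ of each dyadic annulus. Then $D_\lambda(f)\lesa\kappa^{1/2}\|f_\lambda\|_H$, so any such $f$ with $\|f\|_H\le M$ is admissible once $\kappa$ is small in terms of $M$.

\subsection{Finite time blow-up}
By analogy with wave maps, one would like to assume only that $\sup_\lambda D_\lambda(f)$ is small. This statement is false, and so is the one with any $\ell^p$ norm, $p>2$. Define the Besov norm $\|f\|_{H_p}=(\sum_\lambda\|f_\lambda\|_H^p)^{1/p}$.

\begin{theorem}\label{thm:blow}
Let $d\in\{2,3\}$ and let $F$ be the Soler or the Thirring nonlinearity. There is a constant $M_0$ with the following property. For all $m\in\R$, $T>0$, $p>2$ and $\eps>0$ there is $f\in H^{s_d}$ with $\|f\|_H\le M_0$ and $\|f\|_{L^2}\le\eps$, whose maximal solution $\psi$ is defined precisely on $[0,T)$ and satisfies
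\[
\sup_{0\le t<T}\|\psi(t)\|_{H_p}\le\eps,\qquad \lim_{t\uparrow T}\|\psi(t)\|_H=\infty .
\]
In particular $(\sum_\lambda D_\lambda(f)^p)^{1/p}\lesa\eps$.
\end{theorem}

Thus large data global well-posedness fails in the critical space. We know of no earlier blow-up result for these models. Blow-up is known for nonlinearities without gauge invariance \cite{DO1}, while global existence is known in one dimension, see for instance \cite{Huh}.

\begin{remark}
The data in Theorem \ref{thm:blow} are only shown to have critical regularity. The proof also gives smooth solutions on $[0,T]$ with $\|\psi(0)\|_H\le M_0$ and $\|\psi(T)\|_H$ arbitrarily large. We do not decide whether a smooth solution can blow up.
\end{remark}

\subsection{Key ideas and novelties}
Both theorems come from one interaction, in which a high frequency wave travels along a light ray through a wave of much lower frequency. An example of Tao \cite{Tao} shows that this interaction need not be weak when the low frequency wave has small amplitude. For \eqref{eq:cd} it contains a conjugate-linear term, and so it can amplify the high frequency wave.

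To prove Theorem \ref{thm:gwp} we keep this interaction in a linear paradifferential equation. We then show that the amplified part of the solution, although it may be large in $S$, has little effect on still higher frequencies. The main tool is a Schur test which pairs the kernel of the propagator with the flux of charge through light cones. It also gives a short proof, uniform in $m$, of a divisibility property that Tao \cite{Tao} obtained for free massless waves. Divisibility and paradifferential approximation play similar roles in \cite{ST}. Related bilinear estimates in atomic spaces are in \cite{Ca}, and physical space proofs of bilinear estimates are in \cite{KRT}.

For Theorem \ref{thm:blow} we focus infinitely many small waves, of widely separated frequencies, at one point. Each wave changes the transport equation of geometric optics \cite{Lax} for all waves of higher frequency. We arrange three narrow beams which amplify each other in turn, so that amplitudes which are not square summable at the focus come from square summable data. Singularities built from infinitely many layers, each amplifying the next, are known in fluid mechanics; see for instance \cite{CMZ}.

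\subsection{Outline of the paper}
Section \ref{sec:setup} fixes notation and states the estimates taken from \cite{CH}. Sections \ref{sec:bil} and \ref{sec:mult} contain the bilinear and multilinear estimates, and Theorem \ref{thm:gwp} is proved in Section \ref{sec:proof1}. Section \ref{sec:go} reduces the construction of solutions to an ordinary differential equation, which is analysed in Section \ref{sec:cascade}. Theorem \ref{thm:blow} is proved in Section \ref{sec:proof2}.

\section{Setup}\label{sec:setup}

Until the end of Section \ref{sec:proof1} all constants are independent of $m$. We write $\lr{\cdot}=\lr{\cdot}_1$.

\subsection{Dirac equation}
The matrices $\alpha^j=\gamma^0\gamma^j$ and $\beta=\gamma^0$ are anticommuting Hermitian involutions. After a unitary change of basis (the Majorana representation), $\alpha^j$ and $i\beta$ are real. We denote complex conjugation by $u^*$. A \emph{free wave} is a function $u=\mc U_m(t)f$ with $f\in L^2$, and then $u^*$ is a free wave too. If $d=3$ let $\mc J=\alpha^1\alpha^2\alpha^3$. This matrix is real and antisymmetric, $\mc J^2=-1$, and it commutes with $\alpha^j$ and anticommutes with $\beta$.

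A \emph{null matrix} is a matrix which anticommutes with every $\alpha^j$. The null matrices have the basis $\{\beta\}$ if $d=2$, and $\{\beta,\beta\mc J\}$ if $d=3$. Equation \eqref{eq:cd} reads
\[
(\p_t+\alpha\cdot\nabla+im\beta)\psi=i\mc F(\psi,\psi,\psi),
\]
where $\mc F$ is the symmetric real-trilinear form associated with $\beta F$. Moreover $\beta F$ is a linear combination of terms $(\psi^\dagger B\psi)B'\psi$ with null matrices $B,B'$. For the two models, the Fierz identity \cite[Remark 2.1]{CH} gives
\begin{equation}\label{eq:models}
\beta F(\psi)=\sum_{B\in\mc B}(\psi^\dagger B\psi)B\psi ,
\end{equation}
with $\mc B=\{\beta,\beta\mc J\}$ for the Thirring model in $d=3$, and $\mc B=\{\beta\}$ otherwise.

For $\omega\in\sph$ let $\Pi_\omega=\frac12(1+\alpha\cdot\omega)$ and let $E_\omega$ be its range. For null $B$ and $v\in E_\omega$,
\begin{equation}\label{eq:proj}
\Pi_\omega B=B\Pi_{-\omega},\qquad |\Pi_{-\omega'}v|^2=\tfrac12(1-\omega\cdot\omega')|v|^2 .
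\end{equation}
Summing over the above basis of null matrices, we put
\[
[u,v]=\sum_B\big(|u^\dagger Bv|+|u^\dagger Bv^*|\big)=[v,u]=[u^*,v].
\]
The next lemma allows us always to pair a high frequency with a low one.

\begin{lemma}\label{lem:pl}
For all spinors, $|u_0^\dagger\mc F(u_1,u_2,u_3)|\lesa[u_0,u_1][u_2,u_3]+[u_0,u_2][u_1,u_3]$.
\end{lemma}
\begin{proof}
It suffices to bound the third pairing $[u_0,u_3][u_1,u_2]$ by the right hand side. Let $\pi$ be the identity if $d=2$, and the orthogonal projection onto $\ker(\mc J-i)$ if $d=3$. The bilinear form $x^T\beta y$ is antisymmetric. If $d=3$, the two eigenspaces of $\mc J$ are orthogonal for this form and are exchanged by conjugation. Hence in both dimensions
\[
[u,v]\approx\sum_{x\in\{\pi u,\pi u^*\}}\ \sum_{y\in\{\pi v,\pi v^*\}}|x^T\beta y| .
\]
The range of $\pi$ is two dimensional, so on it the form is a multiple of the determinant. Now use
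\[
\det(x_0,x_3)\det(x_1,x_2)=\det(x_0,x_2)\det(x_1,x_3)-\det(x_0,x_1)\det(x_2,x_3).\qedhere
\]
\end{proof}

\subsection{Function spaces}
Let $U^b$ and $V^b$ be the usual spaces of $L^2$-valued functions \cite{HHK}, and put $U^b_m=\mc U_m(t)U^b$ and $V^b_m=\mc U_m(t)V^b$. Time intervals are of the form $I=[t_0,t_1)$, and multiplication by $\ind_I$ has norm at most one on $U^b$. Every $v\in V^b$ can be written as
\begin{equation}\label{eq:steps}
v=\sum_{n\ge0}v^n,\qquad v^n\text{ a step function with }O(2^{nb})\text{ steps},\qquad \|v^n\|_{L^\infty L^2}\lesa2^{-n}\|v\|_{V^b};
\end{equation}
see \cite[Proposition 2.5]{HHK}. We have $U^b\subset V^b\subset U^c$ for $b<c$. Therefore, for $1\le b<c$ and some $\theta>0$,
\begin{equation}\label{eq:interp}
\|v\|_{U^c}\lesa\|v\|_{V^b}^{1-\theta}\|v\|_{L^\infty L^2}^\theta .
\end{equation}

Fix $a<2$ so close to $2$ that the results of \cite{CH} apply and the dual exponent satisfies $a'\le\frac52$. Put
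\[
w_\lambda=\lambda^{\sigma_d}\lr{\lambda}_m^{\frac12},\qquad
\fs_\lambda(\psi)=w_\lambda\|\psi_\lambda\|_{U^a_m},\qquad
\|\psi\|_S^2=\sum_\lambda\fs_\lambda(\psi)^2 .
\]
The space $S^{s,\sigma}_m$ is defined in the same way with the weight $\lambda^\sigma\lr\lambda_m^{s-\sigma}$. If $\psi\in S^{s,\sigma}_m$, then $\mc U_m(-t)\psi(t)$ has a limit in $H^{s,\sigma}_m$ as $t\to\infty$. Let $S(I)$ consist of the elements of $S$ which vanish outside $I$. On $I=[t_0,t_1)$ define
\[
\mc N(\psi_1,\psi_2,\psi_3)=i\,\ind_I(t)\int_{t_0}^t\mc U_m(t-s)\mc F(\psi_1,\psi_2,\psi_3)\,ds,\qquad \mc N(\psi)=\mc N(\psi,\psi,\psi).
\]
A solution on $I$ is an element of $S(I)$ with $\psi=\ind_I\mc U_m(t-t_0)f+\mc N(\psi)$. It is continuous on $I$ with values in $H$. By Minkowski's inequality, the Duhamel integral maps $L^1_tH$ to $S$.

\subsection{Known estimates}
We use four results of \cite{CH}. They hold for all our nonlinearities by \cite[Remark 2.1]{CH}. A function has \emph{frequency $\lambda$} if its Fourier support lies in $\{|\xi|\approx\lambda\}$.

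First, the $U^a_m$ norm of the Duhamel integral of $G_\lambda$ is bounded by a constant times the supremum of $|\int\varphi_\lambda^\dagger G\,dxdt|$ over $\|\varphi\|_{V^{a'}_m}\le1$ \cite[Lemma 2.12]{CH}.

Second, a free wave $u$ of frequency $\lambda$ satisfies, for $m\neq0$ \cite[Lemma 3.2]{CH},
\begin{equation}\label{eq:str}
\|u\|_{L^{2(d+2)/d}_{t,x}}\lesa|m|^{-\frac1{d+2}}\lr\lambda_m^{\frac12}\|u(0)\|_{L^2}.
\end{equation}

Third, free waves $u,v$ of frequencies $\mu\le\lambda$ satisfy
\begin{equation}\label{eq:bil}
\|[u,v]\|_{L^2_{t,x}}\lesa w_\mu g(\mu,\lambda)\|u(0)\|_{L^2}\|v(0)\|_{L^2},\qquad
g(\mu,\lambda)=\Big(\frac{\mu\lr\lambda_m}{\lambda\lr\mu_m}\Big)^{\frac14}.
\end{equation}
This is \cite[Corollary 4.4]{CH} summed over the angle. Note that $g\le1$ and $w_\mu g(\mu,\lambda)\le(\mu/\lambda)^{1/4}w_\lambda$.

Fourth, given four dyadic numbers $\lambda,\mu_1,\mu_2,\mu_3$, let $\gamma$ be the ratio of the smallest to the second smallest if the two largest are comparable, and let $\gamma=0$ otherwise. By \cite[Theorem 5.1]{CH} there is $\epsilon_0>0$ such that
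\begin{equation}\label{eq:quad}
w_\lambda\Big|\int\varphi_\lambda^\dagger\mc F(\psi_{1,\mu_1},\psi_{2,\mu_2},\psi_{3,\mu_3})\,dxdt\Big|
\lesa\gamma^{\epsilon_0}\|\varphi\|_{V^{a'}_m}\prod_{j=1}^3\fs_{\mu_j}(\psi_j).
\end{equation}
If $\lambda\ll\min\{\mu_1,\mu_2,\mu_3,|m|\}$, the exponent can be taken larger than $\sigma_d$.

For any $\epsilon>0$, Cauchy--Schwarz in the two largest indices and Schur's test in the two smallest give
\begin{equation}\label{eq:sum}
\Big\|\sum_{\mu_1,\mu_2,\mu_3}\gamma^\epsilon c_1(\mu_1)c_2(\mu_2)c_3(\mu_3)\Big\|_{\ell^2_\lambda}\lesa\prod_j\|c_j\|_{\ell^2}.
\end{equation}
In particular $\mc N$ is a bounded trilinear map on $S(I)$.

\section{Bilinear estimates}\label{sec:bil}

We measure the effect of a wave on other waves by the seminorms
\[
z(u)=\sup\big\{\|[\chi,u]\|_{L^2_{t,x}}:\chi\text{ a free wave},\ \|\chi(0)\|_{L^2}\le1\big\},\qquad
Z(\psi)^2=\sum_\lambda z(\psi_\lambda)^2 .
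\]
No frequency restriction is placed on $\chi$. If $u$ has frequency $\lambda$, then
\begin{equation}\label{eq:z}
z(u)\lesa w_\lambda\|u\|_{U^2_m},\qquad\text{and hence}\qquad Z(\psi)\lesa\|\psi\|_S .
\end{equation}
For free $u$ this follows from \eqref{eq:bil}: the frequencies of $\chi$ below $C\lambda$ give a geometric series, and the higher ones give almost orthogonal products. The general case follows by decomposing into atoms.

\subsection{Waves at separated times}
A \emph{step wave with $J$ steps} is a function $\chi=\sum_{j=1}^J\ind_{I^j}\chi_j$, with disjoint intervals $I^j$ and free waves $\chi_j$ satisfying $\|\chi_j(0)\|_{L^2}\le1$. Let $\chi,\chi'$ be two such waves, let $B,B'$ be null matrices of norm at most one, and fix a real radial $p\in C_0^\infty(\R^d\setminus\{0\})$. For scalar functions $G,G'\in L^2(\R^{1+d})$ consider
\[
\mc K(G,G')=\iint\big\langle\mc U_m(t-s)p(-i\nabla/\lambda)(B\chi G)(s),\,(B'\chi'G')(t)\big\rangle_{L^2_x}\,ds\,dt .
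\]
Given $L_0\ge\lambda^{-1}$, let $I_0=[0,L_0)$ and $I_k=[2^{k-1}L_0,2^kL_0)$ for $k\ge1$. Let $\mc K_{kl}$ be the norm of $\mc K$ restricted to $s\in-I_k$ and $t\in I_l$.

\begin{lemma}\label{lem:key}
Let $\lambda\ge|m|$ and $(k,l)\ne(0,0)$. Put $L=2^{\max\{k,l\}}L_0$ and $\Delta=1+m^2L/\lambda$. Then
\[
\mc K_{kl}\lesa\Big(\frac\lambda L\Big)^{\frac{d-1}2}\Delta^{-\frac12}\min\big\{J\Delta,\ \lambda L\,2^{-|k-l|/2}\big\}.
\]
\end{lemma}
\begin{proof}
By scaling we may take $\lambda=1$, so that $|m|\le1\le L$. The time difference lies in $[L/2,2L]$. Let $E(t,r)$, $r=|x|$, be the kernel of $\lr\nabla_m^{-1}\sin(t\lr\nabla_m)p(-i\nabla)$. With $\omega=x/|x|$, the kernel of $\mc U_m(t)p(-i\nabla)$ is
\[
K=(\p_t-\alpha\cdot\nabla-im\beta)E=(\p_t+\p_r)E-2\Pi_\omega\p_rE-im\beta E .
\]
Put $h=L^{-(d-1)/2}\Delta^{-1/2}$, $\delta=\Delta/L=L^{-1}+m^2$ and $\mathbf k(t,x)=h\lr{(t-r)/\Delta}^{-2}$. We claim that for $L/2\le t\le2L$,
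\begin{equation}\label{eq:E}
|E|+|\p_rE|\lesa\mathbf k,\qquad|(\p_t+\p_r)E|\lesa\delta\mathbf k .
\end{equation}

Let $r\le L/4$. If $|m|$ is small, the phase is non-stationary and all three quantities are $O(L^{-N})$. Otherwise $\delta\mathbf k\approx L^{-d/2}$, and \eqref{eq:E} is the usual Klein--Gordon decay.

Let $r\ge L/4$. In polar coordinates, $E$ is a sum of four terms
\[
r^{-\frac{d-1}2}\int_{\rho\approx1}e^{i(\pm t\lr\rho_m\pm r\rho)}b(r,\rho)\,d\rho,\qquad|\p_r^j\p_\rho^nb|\lesa r^{-j}.
\]
The terms with equal signs, and their derivatives, are $O((t+r)^{-N})$. For opposite signs the $\rho$-derivative of the phase is $\pm(t-r)+O(m^2L)$, the second derivative has size $m^2L$, and the higher ones are $O(m^2L)$. Van der Corput's lemma bounds the integral by $\Delta^{-1/2}$, and integration by parts bounds it by $|t-r|^{-2}$ if $|t-r|\gg\Delta$. Finally $\p_t+\p_r$ produces a factor $\lr\rho_m-\rho=O(m^2)$ or $O(r^{-1})$. This proves \eqref{eq:E}.

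In particular $|K|\lesa h$. Since $\|\chi G\|_{L^1(I\times\R^d)}\le|I|^{1/2}\|G\|_{L^2}$, we get $\mc K_{kl}\lesa hL2^{-|k-l|/2}$, which is the second bound.

For the first bound put $n_\omega(u)=|\Pi_{-\omega}u|+\delta^{1/2}|u|$. The matrix $B'^\dagger\beta B$ is null, so it exchanges $E_\omega$ and $E_{-\omega}$, and $|m|\le\delta^{1/2}$. Thus \eqref{eq:proj} and \eqref{eq:E} give
\[
|(B'v)^\dagger KBu|\lesa\mathbf k\,n_\omega(u)\,n_\omega(v).
\]
A free wave $u$ satisfies $\p_t|u|^2+\nabla\cdot(u^\dagger\alpha u)=0$. Let $\Theta'=\lr{\cdot/\Delta}^{-2}$, fix $(s,y)$, and let $\omega$ be the direction of $x-y$. Then
\[
\frac d{dt}\int\Theta(t-s-|x-y|)|u|^2dx=2\int\Theta'(t-s-|x-y|)|\Pi_{-\omega}u|^2dx .
\]
The oscillation of $\Theta$ is $\pi\Delta$. We apply this to each step of $\chi'$ and use $\delta L=\Delta$ to obtain
\[
\sup_{s,y}\int_{I_l}\int\mathbf k(t-s,x-y)\,n_\omega(\chi'(t,x))^2\,dxdt\lesa Jh\Delta .
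\]
The same computation, with $(t,x)$ fixed and with the same $\omega$, bounds the integral of $\mathbf k\,n_\omega(\chi(s,y))^2$ over $-I_k\times\R^d$. Now apply Cauchy--Schwarz with respect to the measure $\mathbf k\,dydsdxdt$, pairing $G$ with $n_\omega(\chi')$ and $G'$ with $n_\omega(\chi)$. This gives $\mc K_{kl}\lesa Jh\Delta$.
\end{proof}

\subsection{Divisibility}

\begin{theorem}\label{thm:step}
If $\chi$ is a step wave with $J$ steps and $u$ has frequency $\lambda$, then $\|[\chi,u]\|_{L^2_{t,x}}\lesa J^{1/4}w_\lambda\|u\|_{U^2_m}$.
\end{theorem}
\begin{proof}
We may assume that $u$ is free and that $J$ is a power of two. Choose $p=\tilde p^2$, where $\tilde p(\cdot/\lambda)=1$ on the Fourier support of $u$, and take $\chi'=\chi$, $B'=B$. Let $C(J)$ be the best constant in $|\mc K(G,G)|\le C(J)w_\lambda^2\|G\|_{L^2}^2$ over all such $\chi$ and $B$. By duality we need $C(J)\lesa J^{1/2}$, and \eqref{eq:z} gives $C(1)\lesa1$.

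Split the steps into two halves at a time which we translate to $0$. We claim that $\mc K$, restricted to $s<0\le t$, has norm $O(J^{1/2}w_\lambda^2)$. This gives $C(J)\le C(J/2)+O(J^{1/2})$, and the theorem follows.

If $\lambda<|m|$, the kernel is $O(\lambda^d(1+\lambda^2|t|/|m|)^{-d/2})=O(w_\lambda^2/|t|)$, and the claim follows from Hilbert's inequality. If $\lambda\ge|m|$, take $L_0=\lambda^{-1}$. Then $\mc K_{00}\lesa\lambda^dL_0\le w_\lambda^2$. For the other blocks, the geometric mean of the two bounds in Lemma \ref{lem:key} is at most $J^{1/2}w_\lambda^22^{-|k-l|/4}$. Schur's test completes the proof.
\end{proof}

\begin{corollary}\label{cor:div}
Let $\psi\in S(I)$.
\begin{enumerate}
\item[(i)] For all $\varphi\in V^{a'}_m$ we have $\|[\varphi,\psi_\lambda]\|_{L^2_{t,x}}\lesa z(\psi_\lambda)^{1/2}\fs_\lambda(\psi)^{1/2}\|\varphi\|_{V^{a'}_m}$.
\item[(ii)] For $\delta>0$ there is a partition of $I$ into $O(1+\delta^{-5}\|\psi\|_S^5)$ intervals $I^j$ with $Z(\ind_{I^j}\psi)\le\delta$.
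\end{enumerate}
\end{corollary}
\begin{proof}
(i) For a step wave with $J$ steps we have the two bounds $J^{1/2}z(\psi_\lambda)$ and $CJ^{1/4}\fs_\lambda(\psi)$. Apply their geometric mean to the pieces in \eqref{eq:steps}. The series converges since $3a'/8<1$.

(ii) For any $J$ disjoint intervals, Theorem \ref{thm:step} gives $\sum_jz(\ind_{I^j}\psi_\lambda)^2\lesa J^{1/2}\fs_\lambda(\psi)^2$. So in any disjoint family, the $J$-th largest of the numbers $z(\ind_{I^j}\psi_\lambda)$ is $O(J^{-1/4}\fs_\lambda(\psi))$. Their $\ell^5$ norm is therefore $O(\fs_\lambda(\psi))$, and Minkowski's inequality yields
\[
\sum_jZ(\ind_{I^j}\psi)^5\lesa\|\psi\|_S^5 .
\]
Also $z(\ind_{I'}\psi_\lambda)\lesa|I'|^{1/2}\|\psi_\lambda\|_{L^\infty}$. By dominated convergence, $Z(\ind_{I'}\psi)$ is continuous in the endpoints of $I'$ and tends to $0$ with $|I'|$. Now choose consecutive intervals on which $Z=\delta$ for as long as this is possible.
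\end{proof}

\subsection{Dispersed waves}
A dispersed wave can interact strongly with a general test wave. We show that it cannot do so with the test waves that arise when $z$ is dualised.

\begin{lemma}\label{lem:disp}
Let $\chi$ be a free wave with $\|\chi(0)\|_{L^2}\le1$, let $B$ be a null matrix of norm at most one, and let $G$ be supported in $\{t\ge t_0\}$ with $\|G\|_{L^2}\le1$. Put
\begin{equation}\label{eq:test}
\varphi(s)=\ind_{[0,t_0)}(s)\int\mc U_m(s-t)P_\lambda(B\chi G)(t)\,dt .
\end{equation}
For every $\eta>0$ there is $C_\eta$ such that for all $f$ and $\mu$,
\[
\|[\varphi,\mc U_m(t)f_\mu]\|_{L^2_{t,x}}\le w_\lambda\big(\eta\,w_\mu\|f_\mu\|_{L^2}+C_\eta D_\mu(f)\big).
\]
\end{lemma}
\begin{proof}
By the dual of \eqref{eq:z}, $\varphi$ is the restriction to $[0,t_0)$ of a free wave of $L^2$ norm $O(w_\lambda)$. Write $u=\mc U_m(t)f_\mu$, normalise $w_\mu\|f_\mu\|_{L^2}=1$, and let $K$ be large in terms of $\eta$. If $\mu\ge K\lambda$ or $\mu\le\min\{\lambda,|m|\}/K$, then \eqref{eq:bil} gives the bound $CK^{-1/4}w_\lambda$. So assume $\min\{\lambda,|m|\}/K\le\mu\le K\lambda$.

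\smallskip\noindent\emph{Case 1: $\lambda\le K^8|m|$.} Here $\mu\approx_K\lambda\lesa_K|m|$, and we use $\|[\varphi,u]\|_{L^2}\lesa\|\varphi\|_{L^4}\|u\|_{L^4}$ on $\R_+\times\R^d$. If $d=2$, then \eqref{eq:str} bounds this by $C_Kw_\lambda D_\mu(f)$. If $d=3$, we use $\|\cdot\|_{L^4}\le\|\cdot\|_{L^{10/3}}^{5/6}\|\cdot\|_{L^\infty}^{1/6}$ and \eqref{eq:str} for both factors, and Bernstein's inequality for $\varphi$. This gives $C_Kw_\lambda D_\mu(f)^{1/6}$, and Young's inequality concludes the case.

\smallskip\noindent\emph{Case 2: $\lambda>K^8|m|$.} Here $|m|\le K\mu$. By duality we must bound a form $\mc K$ with $J=1$, built from $u$ or $u^*$ at times in $[0,t_0)$ and from $\chi$ at times after $t_0$. Centre the dyadic intervals at $t_0$ and take $L_0=K^4/\mu$.

The part of $\varphi$ generated in $t_0+I_0$ also has norm $O(w_\lambda)$. Hence the block $(0,0)$ contributes at most
\[
Cw_\lambda L_0^{\frac12}\|u\|_{L^\infty(\R_+\times\R^d)}\lesa K^2w_\lambda D_\mu(f).
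\]
For the other blocks we use Lemma \ref{lem:key}; their contribution is multiplied by $\|f_\mu\|_{L^2}=w_\mu^{-1}$. If $m^2L\le\lambda$, the first bound gives $\mc K_{kl}\lesa(\lambda/L)^{(d-1)/2}$. The sum of these is $O(K^{-2}w_\lambda w_\mu)$. If $m^2L>\lambda$, we take the geometric mean of the two bounds with weights $\frac78$ and $\frac18$, and obtain
\[
\mc K_{kl}\lesa\lambda^{d-1}(\lambda L)^{-\frac{d-2}2}\Big(\frac{|m|}\lambda\Big)^{\frac34}2^{-\frac{|k-l|}{16}}
\le(\lambda|m|)^{\frac{d-1}2}\Big(\frac{|m|}\lambda\Big)^{\frac14}2^{-\frac{|k-l|}{16}}
\le K^{-1}w_\lambda w_\mu2^{-\frac{|k-l|}{16}} .
\]
Schur's test finishes the proof.
\end{proof}

\section{Multilinear estimates and perturbation theory}\label{sec:mult}

The part of $\mc N$ in which the third factor has the highest frequency is
\[
\mc T_{\psi_1,\psi_2}\psi_3=\sum_{\mu_1,\mu_2\le\mu_3}\frac{\mc N(\psi_{1,\mu_1},\psi_{2,\mu_2},\psi_{3,\mu_3})}{\#\{j:\mu_j=\mu_3\}} .
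\]
Thus $\mc N(\psi_1,\psi_2,\psi_3)=\mc T_{\psi_1,\psi_2}\psi_3+\mc T_{\psi_1,\psi_3}\psi_2+\mc T_{\psi_2,\psi_3}\psi_1$.

\begin{theorem}\label{thm:tri}
We have $\displaystyle\|\mc T_{\psi_1,\psi_2}\psi_3\|_S\lesa\|\psi_3\|_S\prod_{j=1,2}Z(\psi_j)^{\frac14}\|\psi_j\|_S^{\frac34}$.
\end{theorem}
\begin{proof}
Let $\mu_1,\mu_2\le\mu_3$. Only $\lambda\lesa\mu_3$ contributes, and then $w_\lambda\lesa w_{\mu_3}$. By Lemma \ref{lem:pl}, Cauchy--Schwarz and Corollary \ref{cor:div}(i), the left hand side of \eqref{eq:quad} is at most
\begin{equation}\label{eq:quad2}
C\|\varphi\|_{V^{a'}_m}\,\fs_{\mu_3}(\psi_3)\prod_{j=1,2}z(\psi_{j,\mu_j})^{\frac12}\fs_{\mu_j}(\psi_j)^{\frac12}.
\end{equation}
Take the geometric mean with \eqref{eq:quad}, and apply duality, \eqref{eq:sum} and H\"older's inequality.
\end{proof}

\begin{theorem}\label{thm:stab}
For every $R\ge1$ there is $C_R$, independent of $m$ and of $I=[t_0,t_1)$, such that the following holds whenever $\|\Psi\|_{S(I)}\le R$.
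\begin{enumerate}
\item[(i)] The operators $1-3\mc N(\Psi,\Psi,\cdot)$ and $1-3\mc T_{\Psi,\Psi}$ have inverses on $S(I)$ of norm at most $C_R$.
\item[(ii)] If $\delta=\|\Psi-\ind_I\mc U_m(t-t_0)f-\mc N(\Psi)\|_S\le C_R^{-1}$, then there is a solution $\psi$ on $I$ with $\psi(t_0)=f$ and $\|\psi-\Psi\|_S\le C_R\delta$.
\end{enumerate}
Moreover, solutions in $S(I)$ are unique, and they belong to $S^{s,\sigma}_m$ if $f\in H^{s,\sigma}_m$ with $s\ge s_d$ and $0\le\sigma\le\sigma_d$.
\end{theorem}
\begin{proof}
(i) Let $\mc L$ be either $3\mc N(\Psi,\Psi,\cdot)$ or $3\mc T_{\Psi,\Psi}$. In every term of $\mc L$, one of the two low frequency factors is $\Psi$. So Theorem \ref{thm:tri} gives
\[
\|\mc L(\ind_{I'}e)\|_S\lesa Z(\ind_{I'}\Psi)^{\frac14}R^{\frac74}\|\ind_{I'}e\|_S .
\]
By Corollary \ref{cor:div}(ii), $I$ splits into $J=O(R^{40})$ consecutive intervals on which this operator norm is at most $\frac12$. We solve $e-\mc Le=g$ on these intervals in turn. The pieces satisfy $\|e_j\|_S\le2\|g\|_S+\sum_{i<j}\|e_i\|_S$, and so $\|e\|_S\le2^{J+1}\|g\|_S$.

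(ii) For $\psi=\Psi+e$ the equation is
\[
e-3\mc N(\Psi,\Psi,e)=\big(\ind_I\mc U_m(t-t_0)f+\mc N(\Psi)-\Psi\big)+3\mc N(\Psi,e,e)+\mc N(e).
\]
By (i) and the contraction principle it has a solution with the stated bound, after enlarging $C_R$.

The difference $e$ of two solutions $\psi,\psi'$ with the same data satisfies $e=\mc N(\psi,\psi,e)+\mc N(\psi,\psi',e)+\mc N(\psi',\psi',e)$. It vanishes successively on intervals where $Z$ is small for both solutions.

For the last claim let $v(\lambda)=\min\{K,\lambda^\sigma\lr\lambda_m^{s-\sigma}/w_\lambda\}$, and let $S_v$ carry the extra weight $v$. Let $\mu_1\le\mu_2\le\mu_3$ and $\lambda\lesa\mu_3$. Then $v(\lambda)\lesa v(\mu_1)+v(\mu_3)$ unless $\lambda\ll\min\{\mu_1,|m|\}$. In that case $v(\lambda)\lesa\gamma^{-\sigma_d}v(\mu_1)$, and the exponent in \eqref{eq:quad} exceeds $\sigma_d$. Take the geometric mean of \eqref{eq:quad} and \eqref{eq:quad2} with a small weight $2\theta$ on the latter. At least one of the two low frequency factors does not carry $v$. Hence, uniformly in $K$,
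\[
\|\mc N(\ind_{I'}\psi)\|_{S_v}\lesa Z(\ind_{I'}\psi)^\theta\|\psi\|_S^{2-\theta}\|\ind_{I'}\psi\|_{S_v}.
\]
The right hand side is finite, and it can be absorbed on each interval of a partition independent of $K$. Now let $K\to\infty$.
\end{proof}

Taking $\Psi=\ind_I\mc U_m(t-t_0)f$ on a short interval gives local existence for every $f\in H$, with a lifespan that is uniform on compact subsets of $H$. This defines the maximal solution in Theorem \ref{thm:blow}.

\section{Proof of Theorem \ref{thm:gwp}}\label{sec:proof1}

Let $I=\R_+$, $u=\ind_I\mc U_m(t)f$ and $\mc T=\mc T_{u,u}$. The operator $\mc T$ need not be small on $S$, but it is small as a map into the seminorm $Z$.

\begin{proposition}\label{prop:small}
For all $M,\eta>0$ there is $\eps>0$ such that $\|f\|_H\le M$ and $\|D_\lambda(f)\|_{\ell^2}\le\eps$ imply $Z(\mc T\phi)\le\eta\|\phi\|_S$ for all $\phi\in S(I)$.
\end{proposition}
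\begin{proof}
Let $\|\phi\|_S=1$ and $r=\mc T\phi$, so that $\|r\|_S\lesa M^2$. Put
\[
y_\lambda=\sup_{t_0\ge0}z\big(\ind_{[t_0,\infty)}\mc U_m(t-t_0)r_\lambda(t_0)\big).
\]
Given $0<\delta<1$, stop each time that $\mc U_m(-t)r_\lambda(t)$ has moved by $\delta\|r_\lambda\|_{U^a_m}$. There are $O(\delta^{-a})$ stopping times $t_j$. By \eqref{eq:interp}, the function $\sum_j\ind_{[t_j,t_{j+1})}\mc U_m(t-t_j)r_\lambda(t_j)$ differs from $r_\lambda$ by $O(\delta^\theta\|r_\lambda\|_{U^a_m})$ in $U^2_m$. So \eqref{eq:z} gives
\begin{equation}\label{eq:Zr}
Z(r)\lesa\delta^\theta M^2+\delta^{-a}\|y_\lambda\|_{\ell^2}.
\end{equation}

By duality, $y_\lambda$ is bounded by a constant times
\[
\sum_{\mu_1,\mu_2\le\mu_3}\sup_\varphi\Big|\int\varphi^\dagger\mc F(u_{\mu_1},u_{\mu_2},\phi_{\mu_3})\,dxdt\Big|,
\]
where $\varphi$ is of the form \eqref{eq:test}. Since $\|\varphi\|_{V^{a'}_m}\lesa w_\lambda$, each term obeys the bound $C\gamma^{\epsilon_0}\fs_{\mu_1}(u)\fs_{\mu_2}(u)\fs_{\mu_3}(\phi)$ by \eqref{eq:quad}. Put $c_\mu=\eta_1\fs_\mu(u)+C_{\eta_1}D_\mu(f)$. By Lemma \ref{lem:pl}, Lemma \ref{lem:disp} and Corollary \ref{cor:div}(i), each term also obeys the bound
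\[
C\big(c_{\mu_1}\fs_{\mu_2}(u)+\fs_{\mu_1}(u)c_{\mu_2}\big)\fs_{\mu_3}(\phi).
\]
The geometric mean and \eqref{eq:sum} yield $\|y_\lambda\|_{\ell^2}\lesa(\eta_1M+C_{\eta_1}\eps)^{1/2}M^{3/2}$. In \eqref{eq:Zr} choose first $\delta$, then $\eta_1$, and then $\eps$.
\end{proof}

By Theorem \ref{thm:stab}(i), $\Psi=(1-3\mc T)^{-1}u$ satisfies $\|\Psi\|_S\le R$, where $R$ depends only on $M$. Let $r=\Psi-u=3\mc T\Psi$. Then $Z(r)\le3\eta R$ by Proposition \ref{prop:small}. Since $\mc N(\Psi)=3\mc T_{\Psi,\Psi}\Psi$, we have
\[
\Psi-u-\mc N(\Psi)=-3\mc T_{r,\Psi+u}\Psi .
\]
By Theorem \ref{thm:tri}, the norm of this in $S$ is $O_M(\eta^{1/4})$. For $\eta$ small in terms of $M$, Theorem \ref{thm:stab} gives a unique solution with $\|\psi\|_S\le R+1$, and it gives the additional regularity. Scattering follows from membership of $S$ or $S^{s,\sigma}_m$. Analyticity follows from the implicit function theorem and Theorem \ref{thm:stab}(i). \qed

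\begin{remark}\label{rem:limits}
Theorem \ref{thm:stab} also removes the smallness assumption from the massless limit \cite[Theorem 1.4]{CH}, with $\sigma=\sigma_d$, provided that the limit equation has a solution $\psi^{(0)}\in S(\R_+)$. Indeed, the function $\Psi=(|\nabla|/\lr\nabla_m)^{1/2}\mc U_m(t)\mc U_0(-t)\psi^{(0)}$ is bounded in $S$ uniformly in $m$. Properties (M2) and (M3) in \cite[Section 7]{CH}, which assume no smallness, show that its error in Theorem \ref{thm:stab}(ii) tends to zero. In the same way, (N2) and (N3) in \cite[Section 8]{CH} extend the non-relativistic limit \cite[Theorem 1.8]{CH} to every global Schr\"odinger solution in the space $X_\infty$ defined there.
\end{remark}

\section{High frequency waves on a smooth background}\label{sec:go}

From now on $F$ is given by \eqref{eq:models}. We fix $m$ and $T$ and write $S=S([0,T))$. The construction is carried out in reversed time, so the singularity will be at $(t,x)=(0,0)$.

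A function is \emph{regular} if it lies in $C^1([0,T];H^k)$ for all $k$. Regular functions belong to $S$. A solution in $S$ with data in all $H^k$ is bounded by Theorem \ref{thm:stab}, and hence regular by the classical energy method.

\subsection{Profiles and transport}
For $Y:\R\times\sph\to\C^{N_d}$ put
\[
\mc W_\lambda[Y](t,x)=\lambda^{\frac12}\int_{\sph}Y\big(\lambda(x\cdot\omega-t),\omega\big)\,d\omega .
\]
If $Y$ also depends on time, it is evaluated at the same $t$. With $\widehat Y$ the Fourier transform in the first variable $s$, the spatial Fourier transform of $\mc W_\lambda[Y]$ at $\xi=\lambda\rho\omega$, $\rho>0$, is
\begin{equation}\label{eq:FT}
c_d\lambda^{\frac12-d}\rho^{1-d}\big(e^{-it|\xi|}\widehat Y(\rho,\omega)+e^{it|\xi|}\widehat Y(-\rho,-\omega)\big).
\end{equation}

Let $\mc Y$ be the space of continuous $Y$ such that $Y(s,\omega)\in E_\omega$, $\widehat Y$ is supported in $1\le|\rho|\le2$, and $\|Y\|_{\mc Y}=\sup\lr s^2|Y|<\infty$. For $Y\in\mc Y$, $\mc W_\lambda[Y]$ is a massless free wave of frequency $\lambda$. If $\lambda\ge1+|m|$, then \eqref{eq:FT} gives $\|\mc W_\lambda[Y](t)\|_H\approx\|Y\|_{L^2}$ with absolute constants. The upper bound does not require $Y\in E_\omega$. By \eqref{eq:proj}, for every $\omega'\in\sph$,
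\begin{align}
|\Pi_{-\omega'}\mc W_1[Y](t,t\omega')|&\lesa\|Y\|_{\mc Y}\int|\omega-\omega'|\,\lr{t|\omega-\omega'|^2}^{-2}d\omega\lesa\lr t^{-1}\|Y\|_{\mc Y},\label{eq:ptw}\\
\|\Pi_{-\omega'}\mc W_1[Y](t,t\omega')\|_{L^2_t}&\le\int\|Y(\cdot,\omega)\|_{L^2}\,d\omega .\label{eq:trace}
\end{align}

For a spinor $v$ define the real-linear map
\[
\mc Q_\omega[v]\zeta=2i\sum_{B\in\mc B}\operatorname{Re}(b_B^\dagger\zeta)\,b_B,\qquad b_B=\Pi_\omega Bv=B\Pi_{-\omega}v .
\]
Since $\Pi_\omega B\Pi_\omega=0$, we have $\mc Q_\omega[v]\zeta=3i\Pi_\omega\mc F(v,v,\zeta)$ for $\zeta\in E_\omega$. For regular $\Psi$ let $A_\Psi(t,\omega):E_\omega\to E_\omega$ be the real-linear solution of
\[
\p_tA_\Psi=\mc Q_\omega[\Psi(t,t\omega)]A_\Psi,\qquad A_\Psi(0,\omega)=1 .
\]
It acts pointwise on profiles and preserves $\mc Y$. Put
\[
\Gamma(\Psi)=\int_0^T\sup_\omega|\Pi_{-\omega}\Psi(t,t\omega)|^2dt,\qquad
\mc G[Y](\omega)=\int_0^\infty\mc Q_\omega\big[\mc W_1[Y](t,t\omega)\big]\,dt .
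\]
By \eqref{eq:ptw}, $\mc G$ is a bounded quadratic map from $\mc Y$ to continuous functions of $\omega$.

\begin{lemma}\label{lem:wkb}
Let $\Psi$ be regular, $Y\in\mc Y$ and $W=\mc W_\lambda[A_\Psi Y]$. For $\lambda\ge1+|m|$ the function $W$ is regular and $\|W\|_S\lesa(1+|m|T)e^{C\Gamma(\Psi)}\|Y\|_{L^2}$. As $\lambda\to\infty$,
\[
W-\mc U_m(t)W(0)-3\mc N(\Psi,\Psi,W)\to0,\qquad\mc N(\Psi,W,W)\to0\qquad\text{in }S .
\]
\end{lemma}
\begin{proof}
Write $A=A_\Psi$. We have $(\p_t+\alpha\cdot\nabla)W=\mc W_\lambda[\p_tA\,Y]$ and $\int_0^T\sup_\omega|\p_tA|\,dt\lesa e^{C\Gamma(\Psi)}$. This gives the bound for $W$.

Let $V(t,x)\zeta=3i\mc F(\Psi,\Psi,\zeta)-im\beta\zeta$. The first expression is the Duhamel integral of $\mc W_\lambda[\p_tA\,Y]-VW$. We claim that
\begin{equation}\label{eq:egorov}
V(t,x)\mc W_\lambda[AY]-\mc W_\lambda[V(t,t\omega)AY]\to0\qquad\text{in }L^1([0,T];H).
\end{equation}
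Conjugation and constant matrices commute with $\mc W_\lambda$. So it suffices to treat a scalar $V$ whose Fourier transform is integrable against every polynomial. Multiplication by $e^{ik\cdot x}$ has norm $O(\lr k)$ in $H$ on functions of frequency $\lambda$. By dominated convergence we may therefore fix $t$ and take $V=e^{ik\cdot x}$. Then \eqref{eq:egorov} follows from \eqref{eq:FT}, the expansion $|\xi-k|=|\xi|-k\cdot\xi/|\xi|+O_k(\lambda^{-1})$, and the continuity of translations in $L^2$.

By the equation for $A$, it remains to consider the Duhamel integral of $\mc W_\lambda[Y']$, where $Y'=-\Pi_{-\omega}V(t,t\omega)AY$. It has frequency $\lambda$, and after applying $\mc U_m(-t)$ its total variation in $H$ is $O(1)$. Since $Y'\in E_{-\omega}$,
\[
(\p_t+\alpha\cdot\nabla+im\beta)\Big(-\frac1{2\lambda}\mc W_\lambda[\p_s^{-1}Y']\Big)=\mc W_\lambda[Y']+O_{L^\infty H}(\lambda^{-1}).
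\]
So the Duhamel integral is $O(\lambda^{-1})$ in $L^\infty H$, and it tends to zero in $S$ by \eqref{eq:interp}.

For the second limit we may assume by density that the frequencies of $\Psi$ lie in $[K^{-1},K]$. By \eqref{eq:quad} and \eqref{eq:sum}, the output frequencies outside $[K_1^{-1},K_1]$ contribute $O((K/K_1)^{\epsilon_0/2})$ once $\lambda\ge K_1$. By Bernstein's inequality, the others contribute $O_{K_1}(\|\Psi\|_{L^\infty}\|W\|_{L^\infty L^2}^2)$, which tends to zero.
\end{proof}

\begin{corollary}\label{cor:cont}
If $\Psi,\Psi'$ are regular with norms in $S$ at most $R$, then $\sup_{t,\omega}|A_\Psi-A_{\Psi'}|\lesa_R\|\Psi-\Psi'\|_S$.
\end{corollary}
\begin{proof}
The corresponding waves $W,W'$ have the same data. By Lemma \ref{lem:wkb} and Theorem \ref{thm:stab}(i),
\[
\limsup_{\lambda\to\infty}\|W-W'\|_S\lesa_R\|\Psi-\Psi'\|_S\|Y\|_{L^2}.
\]
The left hand side dominates $\|(A_\Psi-A_{\Psi'})(t)Y\|_{L^2}$ for each $t$. Now let $Y$ concentrate at one direction.
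\end{proof}

\subsection{Adding many small waves}

\begin{proposition}\label{prop:stage}
Let $\psi$ be a regular solution, let $\frac12\le\tau_*\le2$, and let $Y\in C([0,\tau_*];\mc Y)$ be nonzero. Define $\Phi(\tau,\omega)$ by $\p_\tau\Phi=\Phi\,\mc G[Y(\tau)]$ and $\Phi(0)=1$. Let $\eps>0$, $p>2$, $0<t_*\le T$ and $\Lambda\ge1+|m|$. Then there are a regular solution $\psi'$ and a regular $W$, with compact Fourier support in $\{|\xi|\ge\Lambda\}$, such that $\psi'(0)=\psi(0)+W(0)$ and
\begin{enumerate}
\item[(a)] $\|\psi'(t)-\psi(t)-W(t)\|_H+\|W(t)\|_{H_p}\le\eps$ for $0\le t\le T$;
\item[(b)] $\sup_\omega|A_{\psi'}(t)-A_\psi(t)\Phi(\tau_*)|\le\eps$ for $t_*\le t\le T$;
\item[(c)] $\|W(0)\|_H^2\approx\int_0^{\tau_*}\|Y(\tau)\|_{L^2}^2d\tau$;
\item[(d)] $\|W(t)\|_H\lesa\eps+\sup_\tau\|A_\psi(t)\Phi(\tau)Y(\tau)\|_{L^2}$ for $t_*\le t\le T$.
\end{enumerate}
The implicit constants are absolute.
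\end{proposition}
\begin{proof}
Let $n$ be large, $\delta=(\tau_*/n)^{1/2}$ and $Y_i=Y((i-1)\delta^2)$. Starting from $\Psi_0=\psi$, define
\[
W_i=\mc W_{\lambda_i}[A_{\Psi_{i-1}}Y_i],\qquad\Psi_i=\Psi_{i-1}+\delta W_i\qquad(1\le i\le n).
\]
The frequencies $\Lambda\le\lambda_1\ll\lambda_2\ll\cdots$ are chosen in turn, each so large that the $o(1)$ terms below are at most $\delta^4$. Constants may depend on $\psi,Y,m,T$, but not on $n$. Terms $o(1)$ refer to $\lambda=\lambda_i\to\infty$ with $\Psi_{i-1}$ fixed.

We first compute the transport. We have $A_{\Psi_{i-1}}(t)=1+O_i(t)$. So \eqref{eq:ptw} gives
\[
\Pi_{-\omega}W_i(t,t\omega)=\lambda^{\frac12}\Pi_{-\omega}\mc W_1[Y_i](\lambda t,\lambda t\omega)+o(1)\qquad\text{in }L^2_tL^\infty_\omega .
\]
The main term is $O(\lambda^{1/2}\lr{\lambda t}^{-1})$. It tends to zero in $L^1_tL^\infty_\omega$, so its products with the bounded function $\Psi_{i-1}$ are negligible. Consequently $\Gamma(\Psi_i)\le\Gamma(\Psi_{i-1})+C\delta^2+o(1)$, and
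\[
\mc Q_\omega[\Psi_i(t,t\omega)]=\mc Q_\omega[\Psi_{i-1}(t,t\omega)]+\delta^2\lambda\,\mc Q_\omega\big[\mc W_1[Y_i](\lambda t,\lambda t\omega)\big]+o(1)\qquad\text{in }L^1_tL^\infty_\omega .
\]
The first term on the right is negligible for $t\le\lambda^{-1/2}$, and the second for $t\ge\lambda^{-1/2}$. Therefore, uniformly for $t\ge t_*$ and $\omega\in\sph$,
\[
A_{\Psi_i}(t)=A_{\Psi_{i-1}}(t)\big(1+\delta^2\mc G[Y_i]+O(\delta^4)\big)+o(1).
\]
This is an Euler scheme for $\Phi$. Hence
\begin{equation}\label{eq:euler}
\max_{0\le i\le n}\ \sup_{t\ge t_*,\,\omega}|A_{\Psi_i}(t)-A_\psi(t)\Phi(i\delta^2)|\to0\qquad\text{as }n\to\infty .
\end{equation}

Next we correct $\Psi_n$ to a solution. We have $\Gamma(\Psi_i)\le C$, so $\|W_i\|_S\le C$ by Lemma \ref{lem:wkb}. Put $W=\delta\sum_iW_i$. The frequencies are separated, and thus $\|W\|_S\le C$ and $\sup_t\|W(t)\|_{H_p}\le Cn^{1/p-1/2}$. In passing from $\Psi_{i-1}$ to $\Psi_i$, the error $\Psi-\mc U_m(t)\Psi(0)-\mc N(\Psi)$ changes by
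\[
\delta\big(W_i-\mc U_m(t)W_i(0)-3\mc N(\Psi_{i-1},\Psi_{i-1},W_i)\big)-3\delta^2\mc N(\Psi_{i-1},W_i,W_i)-\delta^3\mc N(W_i).
\]
By Lemma \ref{lem:wkb} this is $O(\delta^3)+o(1)$ in $S$. So the error of $\Psi_n=\psi+W$ is $O(n\delta^3)=O(n^{-1/2})$, while $\|\Psi_n\|_S\le C$. For large $n$, Theorem \ref{thm:stab}(ii) gives a regular solution $\psi'$ with the same data as $\Psi_n$ and $\|\psi'-\Psi_n\|_S=O(n^{-1/2})$.

This proves (a), and (b) follows from \eqref{eq:euler} and Corollary \ref{cor:cont}. Finally $\|W(t)\|_H^2\approx\delta^2\sum_i\|A_{\Psi_{i-1}}(t)Y_i\|_{L^2}^2$, which together with \eqref{eq:euler} gives (c) and (d).
\end{proof}

\section{The cascade}\label{sec:cascade}

We need profiles of constant size which are contracted more and more by the transport that they themselves create.

\begin{proposition}\label{prop:cascade}
There are $c_0>0$, times $0=\tau_0<\tau_1<\cdots$ with $\frac12\le\tau_{k+1}-\tau_k\le2$, and paths $Y_k\in C([\tau_k,\tau_{k+1}];\mc Y)$ with the following property. Let $\mathbf A(\tau,\omega)$ be the continuous solution of $\p_\tau\mathbf A=\mathbf A\,\mc G[Y_k(\tau)]$ on $[\tau_k,\tau_{k+1}]$, $k\ge0$, with $\mathbf A(0)=1$. Then
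\[
\|Y_k(\tau)\|_{L^2}=c_0,\qquad\|\mathbf A(\tau)Y_k(\tau)\|_{L^2}\lesa2^{-k/7}.
\]
These objects depend only on $d$ and $F$.
\end{proposition}

\subsection{Three beams}
Let $\omega_0,\omega_1,\omega_2$ be unit vectors in the $x_1x_2$-plane at mutual angles $2\pi/3$. Their indices are read modulo $3$. Let $\kappa$ be small and let $\Omega_j$ be the closed cap of radius $\kappa$ about $\omega_j$. Choose congruent rotationally symmetric $\varrho_j\in C^\infty(\sph)$, supported in $\Omega_j$, with $\varrho_j\ge0$, $\int\varrho_j=1$ and $|\nabla^n\varrho_j|\lesa\kappa^{1-d-n}$. Fix a real function $h$ with $\|h\|_{L^2}=1$ and $\widehat h\in C_0^\infty(1<|\rho|<2)$.

If $d=3$, let $\tilde\omega$ be the reflection of $\omega$ in the $x_1x_2$-plane and let $\mc R=i\alpha^1\alpha^2\beta$. This real involution commutes with $\alpha^1,\alpha^2,\beta$ and anticommutes with $\alpha^3$ and $\mc J$. If $d=2$, put $\tilde\omega=\omega$ and $\mc R=1$. The space $\ker(\mc R-1)\cap E_{\omega_j}$ is one dimensional, and we let $e_j$ be a real unit vector spanning it. A \emph{section} is a continuous function with $\zeta(\omega)\in E_\omega$ and $\zeta(\tilde\omega)=\mc R\zeta(\omega)$.

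For a section $\zeta$ over $\Omega_j$ put
\[
Y_{j,\zeta}(s,\omega)=h\big(s+L(1-\omega_{j+1}\cdot\omega)\big)\varrho_j(\omega)\zeta(\omega),\qquad L=\kappa^{-\frac32}.
\]
This beam travels in direction $\omega_j$ and crosses the ray $x=t\omega_{j+1}$ at time $L$. By symmetry, $\mc G[Y_{j,\zeta}](\tilde\omega)=\mc R\,\mc G[Y_{j,\zeta}](\omega)\mc R$. For $z\in\C$ and $\xi\in\C^{N_d}$ let
\[
\mathsf N_z\xi=\sum_e\operatorname{Im}(z^*e^\dagger\xi)\,ze .
\]
The sum is over $e=e_{j+1}$ and, for the Thirring model in $d=3$, also over $e=\mc Je_{j+1}$. These vectors are orthonormal, so $\mathsf N_z^2=0$.

\begin{lemma}\label{lem:beam}
Suppose that $\sup_{\Omega_j}|\zeta-ue_j|\le\kappa^{1/3}$ for some $u\in\C$ with $|u|=1$. Let $z=\int\varrho_j\,e_j^\dagger\zeta\,d\omega$. Then
\[
\mc G[Y_{j,\zeta}]=-\mathsf N_z+O(\kappa^{\frac12})\quad\text{on }\Omega_{j+1},\qquad
\mc G[Y_{j,\zeta}]=O(\kappa^{\frac23})\quad\text{on }\Omega_j\cup\Omega_{j+2}.
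\]
\end{lemma}
\begin{proof}
On the ray with direction $\omega'$ the beam equals
\[
v(t)=\int h(\phi)\varrho_j\zeta\,d\omega,\qquad\phi=L(1-\omega_{j+1}\cdot\omega)-t(1-\omega'\cdot\omega).
\]

Let $\omega'\in\Omega_{j+1}$. Then $1-\omega'\cdot\omega=\frac32+O(\kappa)$, and $\phi$ vanishes at
\[
t=L+L\frac{(\omega'-\omega_{j+1})\cdot\omega}{1-\omega'\cdot\omega}.
\]
This time varies by $O(L\kappa^2)=O(\kappa^{1/2})$ as $\omega$ ranges over $\Omega_j$. The average $\int\varrho_j\zeta\,d\omega$ is fixed by $\mc R$ and lies within $O(\kappa)$ of $E_{\omega_j}$, so it equals $ze_j+O(\kappa)$. Hence, for some $t'\approx L$,
\[
v(t)=h\big(\tfrac32(t'-t)\big)ze_j+O(\kappa^{\frac12})\qquad\text{in }L^2_t .
\]
Since $i\beta$ is real and commutes with $\mc R$, \eqref{eq:proj} gives $\Pi_{\omega_{j+1}}\beta e_j=\pm i\frac{\sqrt3}2e_{j+1}$. Also $\Pi_{\omega_{j+1}}\beta\mc Je_j=-\mc J\Pi_{\omega_{j+1}}\beta e_j$. Therefore $\mc Q_{\omega_{j+1}}[ze_j]=-\frac32\mathsf N_z$, and integration in $t$ gives the first claim.

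Now let $\omega'\in\Omega_j\cup\Omega_{j+2}$. We must show that $\|\Pi_{-\omega'}v\|_{L^2(\R_+)}\lesa\kappa^{1/3}$. By \eqref{eq:trace} we may replace $\zeta$ by the smooth section $u\Pi_\omega e_j$. We consider three ranges of $t$.

For $0\le t\le L/4$ we have $\phi\ge L/2$, so $v=O(\kappa^N)$ for every $N$.

For $L/4\le t\le\kappa^{-6}$ write $v(t)=P(t-L,X)$ with $X=t\omega'-L\omega_{j+1}$ and $P=\mc W_1[h\varrho_j\zeta]$. By \eqref{eq:FT}, $P(0,x)$ and its derivatives are $O(\lr{\kappa x}^{-N})$. Moreover
\[
|X|^2-(t-L)^2=2tL(1-\omega'\cdot\omega_{j+1})\ge2tL,\qquad\text{so}\qquad|X|-|t-L|\ge L/5 .
\]
By finite speed of propagation, $v(t)$ depends only on the data in $|x|\ge L/5$. Since $\kappa L=\kappa^{-1/2}$, these data are $O(\kappa^N)$ in $H^2$. Thus again $v=O(\kappa^N)$.

For $t\ge\kappa^{-6}$, the directions with $|\omega-\omega'|\le\kappa^2$ contribute $O(\kappa^{d-1})$ by \eqref{eq:trace}. For the remaining directions $|\phi|\gtrsim t\kappa^4$, and they contribute $O(\kappa^N)$.
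\end{proof}

\subsection{Proof of Proposition \ref{prop:cascade}}
We construct a nonvanishing section $\eta(\tau)$ over $\Omega_0\cup\Omega_1\cup\Omega_2$ and put $\zeta=\eta/|\eta|$. On $[\tau_k,\tau_{k+1}]$ it solves
\begin{equation}\label{eq:eta}
\p_\tau\eta=-\mc G[Y_k(\tau)]\eta,\qquad Y_k(\tau)=Y_{k,\zeta(\tau)} .
\end{equation}
This is a locally Lipschitz equation on sections, with a bounded generator. It implies that $\mathbf A\eta$ is constant in $\tau$.

At time $\tau_k$ we maintain complex numbers $u_j$ of modulus one such that
\begin{equation}\label{eq:config}
u_{k+1}=\pm iu_k,\qquad u_{k+2}=\pm e^{3\pi i/4}u_k,\qquad\delta_j:=\sup_{\Omega_j}|\zeta-u_je_j|\le\tfrac12\kappa^{\frac13}.
\end{equation}
Initially $(u_0,u_1,u_2)=(1,i,e^{3\pi i/4})$ and $\eta(0,\omega)=u_j\Pi_\omega e_j$ on $\Omega_j$, so $\delta_j=O(\kappa)$.

Assume \eqref{eq:config}. By Lemma \ref{lem:beam} and continuity, for $\tau\le\tau_k+2$ the section $\eta$ changes on $\Omega_k\cup\Omega_{k+2}$ only by a relative amount $O(\kappa^{2/3})$. In particular the lemma remains applicable, and the number $z$ stays within $O(\kappa^{2/3})$ of its initial value, which we again call $z$. We have $z=u_k+O(\kappa^{1/3})$, and on $\Omega_{k+1}$
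\[
\eta(\tau)=\big(1+(\tau-\tau_k)\mathsf N_z+O(\kappa^{\frac12})\big)\eta(\tau_k).
\]
Write $e=e_{k+1}$. Then $(1+\mathsf N_{u_k})(iu_ke)=(1+i)u_ke$. By the implicit function theorem we can choose $\tau_{k+1}-\tau_k=1+O(\kappa^{1/3})$ so that $\mathsf M=1+(\tau_{k+1}-\tau_k)\mathsf N_z$ satisfies
\[
\mathsf M(u_{k+1}e)=\big(\sqrt2+O(\kappa^{\frac13})\big)u'e,\qquad u'=\pm e^{i\pi/4}u_k .
\]
We replace $u_{k+1}$ by $u'$ and keep the other two numbers. The first two relations in \eqref{eq:config} then hold with $k+1$ in place of $k$.

To estimate the new $\delta_{k+1}$, we compute the derivative of $\xi\mapsto\mathsf M\xi/|\mathsf M\xi|$ on the unit sphere at $\xi=u_{k+1}e$. By continuity it suffices to do so when $z=u_k=1$, $\tau_{k+1}-\tau_k=1$ and $\xi=ie$. If $\mc B=\{\beta\}$, the tangent vector $e$ is shortened by the factor $\frac12$. The complement of $\C e$ is fixed by $\mathsf M$, so it is shortened by $2^{-1/2}$. The images are orthogonal, and the derivative has norm $2^{-1/2}$.

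For the Thirring model in $d=3$, the tangent vector $\mc Je$ is also shortened by $\frac12$ modulo the direction $\mc Ju'e$, but $i\mc Je$ is mapped to that direction and is not shortened. We remove it as follows. The maps $\mc Q_\omega[v]$, and hence $\mathbf A$, commute with the isometries $e^{\theta\mc J}$. At time $\tau_{k+1}$ we replace $\eta$ on $\Omega_{k+1}$ by $e^{\theta(\omega)\mc J}\eta$, where the small angle $\theta(\omega)$ makes this vector orthogonal to $\mc Ju'e$ for the real inner product. The result is again a section, and $|\eta|$ and $|\mathbf A\eta|$ are unchanged. The derivative of the combined map has norm $2^{-1/2}$.

In all cases, for small $\kappa$ the step gives
\[
\delta_{k+1}\mapsto\text{ at most }\tfrac34\delta_{k+1}+C\kappa^{\frac12},\qquad
\delta_j\mapsto\text{ at most }\delta_j+C\kappa^{\frac12}\quad(j=k,k+2).
\]
Each cap is contracted once in every three steps. Hence $\delta_j=O(\kappa^{1/2})$ for all $k$, and \eqref{eq:config} persists.

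In each step $|\eta|$ is multiplied by $\sqrt2+O(\kappa^{1/3})$ on $\Omega_{k+1}$, and by $1+O(\kappa^{2/3})$ on the other caps. So for small $\kappa$, which we now fix, $|\eta(\tau,\omega)|\gtrsim2^{k/7}$ on $[\tau_k,\tau_{k+1}]$. Since $|\mathbf A\eta|\le1$, we get $|\mathbf A\zeta|\lesa2^{-k/7}$. Finally $\|Y_k(\tau)\|_{L^2}=\|\varrho_0\|_{L^2}=:c_0$. \qed

\section{Proof of Theorem \ref{thm:blow}}\label{sec:proof2}

If $\psi$ solves \eqref{eq:cd} with mass $-m$, then $\psi^*(T-t,-x)$ solves it with mass $m$, because $\alpha^j$ and $iB$, $B\in\mc B$, are real. We therefore apply Section \ref{sec:go} with mass $-m$ and reverse time at the end. We may assume $\eps\le1$.

Let $\mathbf A_k=\mathbf A(\tau_k)$ and $\psi^{(0)}=0$. Given $\psi^{(k)}$, apply Proposition \ref{prop:stage} with the path $Y_k$, so that $\Phi=\mathbf A_k^{-1}\mathbf A$, and with $t_*=2^{-k}T$. Choose the accuracy $\eps_k$ so that
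\[
\eps_k\big(1+\sup_\omega|\mathbf A_{k+1}^{-1}|\big)\le c\,2^{-k}\eps ,
\]
where $c$ is a small absolute constant. Choose $\Lambda\ge\eps_k^{-2}$ much larger than $1+|m|$ and than all frequencies of the previously added waves. We obtain $\psi^{(k+1)}$ and a wave $W^{(k)}$.

Put $E_k(t)=A_{\psi^{(k)}}(t)\mathbf A_k^{-1}$. Then $E_0=1$, and (b) gives $|E_{k+1}(t)-E_k(t)|\le2^{-k}$ for $t\ge2^{-k}T$. Thus $|E_k(T)|\le3$, and for every $t_0>0$ the maps $E_k$ are bounded on $[t_0,T]$ uniformly in $k$. By (d) and Proposition \ref{prop:cascade},
\[
\|W^{(k)}(t)\|_H\lesa\eps_k+2^{-k/7}\sup_\omega|E_k(t)|\qquad(2^{-k}T\le t\le T).
\]
Together with (a), this shows that $\psi^{(k)}$ converges in $C([t_0,T];H)$ for every $t_0>0$. The limit $\psi^{(\infty)}$ satisfies $\|\psi^{(\infty)}(T)\|_H\le M_0$, where $M_0$ depends only on $d$ and $F$. Summing (a) gives
\[
\Big\|\psi^{(\infty)}(t)-\sum_kW^{(k)}(t)\Big\|_H\le1,\qquad\|\psi^{(\infty)}(t)\|_{H_p}\le\eps\qquad(0<t\le T).
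\]
The waves $W^{(k)}$ have disjoint Fourier supports and are continuous at $t=0$, and $\|W^{(k)}(0)\|_H\approx c_0$ by (c). Hence for every $K$,
\[
\liminf_{t\downarrow0}\|\psi^{(\infty)}(t)\|_H\ge\Big(\sum_{k<K}\|W^{(k)}(0)\|_H^2\Big)^{\frac12}-1\ge c_1\sqrt K-1 ,
\]
with $c_1>0$ independent of $K$. So the norm tends to infinity.

Regular solutions conserve the $L^2$ norm, and $\|W^{(k)}(0)\|_{L^2}\lesa c_0\Lambda^{-1/2}\le c_0\eps_k$. After decreasing $c$ in terms of $c_0$, we get $\|\psi^{(\infty)}(T)\|_{L^2}\le\eps$. In particular $\psi^{(\infty)}(T)\in H\cap L^2=H^{s_d}$.

Finally let $\psi(t,x)=\psi^{(\infty)}(T-t,-x)^*$ and $f=\psi(0)$. For $T'<T$, the function $\psi$ is the limit in $C([0,T'];H)$ of regular solutions with mass $m$. The set $\psi([0,T'])$ is compact in $H$, so the local solutions with these data have a uniform lifespan. By Theorem \ref{thm:stab}(ii) and uniqueness, each of these local solutions is the limit of the regular ones, and so it coincides with $\psi$. Therefore $\psi\in S([0,T'))$ is the solution with data $f$. It cannot be continued to time $T$, since $\|\psi(t)\|_H\to\infty$. \qed

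\end{document}
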